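# Multiplicative functions in almost all short intervals beyond the 1/log h barrier

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the mean square of the averages of the Liouville function over intervals of length $h$ at height $X$ is at most $(\log X)^{-2+o(1)}$ once $h\ge\exp(C(\log\log X)^2)$. The previous bound was $(\log h)^{-2+o(1)}$. In the same range we prove the bound $\exp(-(2-o(1))M(f;X))$ for every 1-bounded multiplicative function $f$, and the exponent 2 is optimal. For the Liouville function we also improve the known bounds in much shorter intervals.

## 1. Introduction

Let $f:\mathbb N\to\mathbb C$ be multiplicative with $|f|\le1$, and let $10\le h\le X$. Put
$$V_f(X,h)=\frac1X\int_X^{2X}\Big|\frac1h\sum_{x<n\le x+h}f(n)\Big|^2dx,\qquad M=\min_{|t|\le X}\sum_{p\le X}\frac{1-\operatorname{Re}f(p)p^{-it}}p .$$
Throughout, $\lambda$ is the Liouville function and $\chi$ is a Dirichlet character of modulus at most $(\log X)^B$, with $B$ fixed.

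### Previous results

Matomäki and Radziwiłł [MR] (see also [MRT]) proved that $V_\lambda\ll(\log\log h/\log h)^2+(\log X)^{-c}$. The best uniform bound I know of is Menon's [Me, Theorem 1.1]:
$$V_{\lambda\chi}(X,h)\ll_B\frac{(\log\log h)^2}{(\log h)^2}+\frac{(\log\log X)^4}{(\log X)^2}.\tag{1.1}$$
For general $f$ he proved
$$V_f(X,h)\ll e^{-(a-o(1))M}+\frac{(\log\log h)^2}{(\log h)^2}+(\log X)^{-a+o(1)}\tag{1.2}$$
with $a=1$, and with $a=2$ if $f$ is supported on $X^{1-\delta}$-smooth numbers. The factor $(\log h)^{-2}$ is the limit of these arguments, because they estimate trivially the integers with no prime factor below $h$.

More is known at the two ends of the range. For $h\ge X^{1/6+\varepsilon}$, zero-density estimates save any power of $\log X$ for $\lambda$ [Ra], and the estimates of [GM] lower $1/6$ to $2/15$. For fixed $h$, the limit of $V_\lambda$ is given by the two-point Chowla theorem of OpenAI [OA]. Lichtman [Li] improved the saving in that theorem to $(\log X)^{-1+\varepsilon}$. These two results are stated for fixed shifts. A version of [Li] uniform in the shift would give $V_\lambda\ll h^{-1}+(\log X)^{-1+\varepsilon}$.

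### New results

**Theorem 1.** There is an absolute constant $C$ such that, for every $\varepsilon>0$ and $\exp(C(\log\log X)^2)\le h\le X$,
$$V_{\lambda\chi}(X,h)\ll_{B,\varepsilon}\frac{(\log\log X)^2}{(\log X)^2}\Big(\frac{\log X}{\log h}\Big)^{\varepsilon}.$$

For small $\varepsilon$ this is of smaller order than (1.1) throughout its range. At the bottom of the range, (1.1) saves only a power of $\log\log X$, while Theorem 1 saves $(\log X)^{2-\varepsilon}$.

**Theorem 2.** In the same range, for every multiplicative $f$ with $|f|\le1$,
$$V_f(X,h)\ll_\varepsilon(1+M)^4e^{-2M}+\frac{(\log\log X)^2}{(\log X)^2}\Big(\frac{\log X}{\log h}\Big)^{\varepsilon}.$$
In particular $V_f(X,h)\ll_\varepsilon e^{-(2-\varepsilon)M}$.

This removes both the smoothness hypothesis and the middle term from (1.2). The exponent 2 is optimal. Indeed, let $f$ be the indicator of the integers with no prime factor up to $z$, where $2\le z\le X^{1/10}$. Then $M=\log\log z+O(1)$, and Cauchy–Schwarz gives $V_f\gg(\log z)^{-2}\gg e^{-2M}$.

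A different argument treats shorter intervals.

**Theorem 3.** For all $10\le h\le X$,
$$V_{\lambda\chi}(X,h)\ll_B(\log\log X)^2\Big(h^{-1/24}+\frac1{\log h\,\log X}\Big).$$

This improves (1.1) whenever $h\ge(\log\log X)^{49}$. I claim nothing new for smaller $h$.

### The main idea

Split the Dirichlet polynomial of $f$ according to the sizes $e^{j_1},\dots,e^{j_r}$ of the prime factors of $n$ above $\sqrt h$. The pieces have length about $X$, but the mean value theorem remains efficient down to length $X/h$. So, at a given frequency, a piece matters only if it cannot be made much larger by exchanging some of its prime factors for others, within this slack.

This condition forces all $2^r$ subset sums of the $j_i$ into a set with many gaps. The proportion of such tuples decays faster than exponentially in $r$. In effect, only integers with $o(\log\log X)$ such prime factors contribute, and their density is $(\log X)^{-1+o(1)}$.

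This argument occupies Sections 3 and 4. Sections 2 and 5 adapt known techniques, and Section 6 proves Theorem 3.

## 2. Preliminaries

We may assume that $X$ is large. Put
$$L=\log X,\qquad \ell=\log L,\qquad\theta=1/1000,\qquad J_0=\lceil10\ell/\theta\rceil .$$
For an integer $j$, let $\mathcal P_j$ be the set of primes in $(e^j,e^{j+1}]$, and let $A_j(t)=\sum_{p\in\mathcal P_j}f(p)p^{-1-it}$. We have $\sum_{p\in\mathcal P_j}1/p\le2/j$ for $j\ge J_0$.

The polynomial with coefficients $c(n)$ is $D_c(t)=\sum c(n)n^{-1-it}$. The mean value theorem [Mo, Ch. 7] states that, for any interval $K$,
$$\int_K|D_c|^2\ll\sum_n(|K|+n)\frac{|c(n)|^2}{n^2}.\tag{2.1}$$

Fix a smooth $w$ with $1_{[1,3]}\le w\le1_{[1/2,4]}$. By Mellin inversion there is a Schwartz function $\kappa$ with
$$[D_c]_Y(t):=\sum_nc(n)w(n/Y)n^{-1-it}=\int\kappa(\xi)Y^{i\xi}D_c(t+\xi)\,d\xi.\tag{2.2}$$
Put $F_Y(t)=\sum f(n)w(n/Y)n^{-1-it}$ and $F=F_X$.

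Call a measurable set of reals *sparse* if its measure is at most $X^{1/100}$ and its diameter is at most $X$. Define
$$\mathfrak S=\sup\Big\{\int_{\mathcal U}|F|^2:\ \mathcal U\subset[-X/4,X/4]\text{ sparse}\Big\}.$$

**Lemma 1.** We have $V_f(X,h)\ll h^{-1}+\int_{|t|\le X/\sqrt h}|F|^2$.

*Proof.* We use the Saffari–Vaughan argument, as in [MR, Lemma 14]. Put $\Delta_a(y)=\sum_{y<n\le ye^a}f(n)w(n/X)$. For $0\le a\le3h/X$, Plancherel's theorem gives
$$\int_0^\infty|\Delta_a(y)|^2\frac{dy}{y^3}=\frac1{2\pi}\int|F(t)|^2\Big|\frac{e^{a(1+it)}-1}{1+it}\Big|^2dt\ll\int|F(t)|^2\min\Big(\frac hX,\frac1{|t|}\Big)^2dt.$$
Write $(x,x+h]=(x,x+v]\setminus(x+h,x+v]$ and average over $v\in[2h,3h]$. For $x\in[X,2X]$ this gives
$$\Big|\sum_{x<n\le x+h}f(n)\Big|^2\ll\frac Xh\int_0^{3h/X}\big(|\Delta_a(x)|^2+|\Delta_a(x+h)|^2\big)\,da.$$
Hence $V_f\ll\int|F|^2\min(1,X/(h|t|))^2dt$. By (2.1), the range $|t|>X/\sqrt h$ contributes $O(1/h)$. ∎

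**Lemma 2** (cf. [MR, Lemma 8]). Let $J_0\le j\le L$, $k=\lceil L/j\rceil$, $|a_p|\le1$ and $V\ge1$. In any interval of length $2X$, the set where $|\sum_{p\in\mathcal P_j}a_pp^{-1-it}|>1/V$ has measure $O((kV^2)^k)$. For $V=e^{\theta j}$ this is $O(X^{6\theta})$.

*Proof.* The $k$-th power of the polynomial has coefficients $c(n)$ supported on $n>X$, with $|c(n)|\le k!$ and $\sum|c(n)|/n\le1$. Apply (2.1) and Markov's inequality. For the last claim use $k\le e^{\theta j}$ and $kj\le2L$. ∎

Fix an even smooth $\phi$ supported in $[-1,1]$ such that $\hat\phi(t)=\int\phi(v)e^{-itv}dv\ge1_{[-1,1]}(t)$ for all $t$. For $T\ge1$ put $\|D\|_T^2=\int|D(t)|^2\hat\phi(t/T)\,dt$. This is at least $\int_{-T}^T|D|^2$, and
$$\int\hat\phi(t/T)y^{it}dt=2\pi T\phi(T\log y).\tag{2.3}$$

For an integer $J\ge J_0$, let $\beta_J$ be the indicator of the integers with no prime factor in $(e^{J_0},e^J]$. The next lemma is a variant of the sieve-weighted mean value theorems in [MR2] and [Me].

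**Lemma 3.** Let $J_0\le J\le L/10$, and let $\alpha\ge0$ be supported on $[1,X^{1/10}]$. Suppose that $|c|\le\alpha*\beta_J$ and that $c$ is supported in $[N_0,N_0e^K]$, where $N_0\ge X^{1/2}$ and $K\ge1$. Then
$$\|D_c\|_T^2\ll T\sum_n\frac{|c(n)|^2}{n^2}+K\Big(\frac{J_0}J\Big)^2\Big(\sum_a\frac{\alpha(a)}a\Big)^2 .$$

*Proof.* Expand the square using (2.3). The diagonal gives the first term. The off-diagonal terms whose smaller variable lies in $[N,2N]$ contribute
$$\ll\frac T{N^2}\sum_{a,a'}\alpha(a)\alpha(a')\sum_{1\le k\le4N/T}\ \sum_{\substack{N\le n\le2N\\ a\mid n,\ a'\mid n+k}}\beta_J\Big(\frac na\Big)\beta_J\Big(\frac{n+k}{a'}\Big).$$
Here necessarily $k=(a,a')k'$, and $n$ lies in one class modulo $[a,a']\le X^{1/5}$. Sieve $n(n+k)$ by the primes in $(e^{J_0},e^J]$ that do not divide $aa'k'$. At most $L$ primes of this range divide $aa'$, and each exceeds $L$, so omitting them costs a bounded factor. The upper bound sieve shows that the inner sum is
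$$\ll\frac N{[a,a']}\Big(\frac{J_0}J\Big)^2\Big(\frac{k'}{\varphi(k')}\Big)^2.$$
The sum of this over $k'$ is $\ll N^2(J_0/J)^2/(Taa')$. Finally, sum over $a$, $a'$ and the $O(K)$ dyadic values of $N$. ∎

Let $\mathcal N$ be the set of integers divisible by $p^2$ for some $p>e^{J_0}$. It has $O(XL^{-10})$ elements up to $4X$. Let $\omega_J(m)$ count the distinct prime factors of $m$ in $(e^{J_0},e^J]$, and put $b_J(m)=f(m)/(\omega_J(m)+1)$. Ramaré's identity reads
$$f(n)=\sum_{J_0\le j<J}\ \sum_{\substack{pm=n\\p\in\mathcal P_j}}f(p)b_J(m)+f(n)\beta_J(n)+O(1_{\mathcal N}(n)).\tag{2.4}$$
Indeed, the double sum has $\omega_J(n)$ terms. Each has modulus at most $1/\omega_J(n)$, and each equals $f(n)/\omega_J(n)$ if $n\notin\mathcal N$.

## 3. Subset sums in a set with gaps

**Lemma 4.** Let $S\subset\mathbb R$ be closed, with $|[y,y+1]\setminus S|\ge\theta$ for every $y\in S$. Let $k\ge0$, and let $K_0,\dots,K_k$ be intervals of length 1. Let $\mathcal X$ be the set of $(b_0,\dots,b_k)\in\prod K_i$ such that
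$$b_0+\sum_{i\in I}b_i\in S\quad\text{for all }I\subset\{1,\dots,k\}.$$
Then $|\mathcal X|\ll_\delta\delta^k$ for every $\delta\in(0,1)$, uniformly in $S$, $k$ and the $K_i$.

*Proof.* We choose $b_1,b_2,\dots$ in turn. Put $E_I^0=S\cap(K_0+\sum_{i\in I}K_i)$. Given $b_1,\dots,b_n$, define
$$E_I^n=E_I^{n-1}\cap(E^{n-1}_{I\cup\{n\}}-b_n)\qquad(I\subset\{n+1,\dots,k\}).$$
Every point of $\mathcal X$ with these $b_1,\dots,b_n$ satisfies $b_0+\sum_{i\in I}b_i\in E_I^n$ for all such $I$. Write $\mathbb E_I$ for the average over these $I$, and put $\Phi_n=\mathbb E_I|E_I^n|$. Then $\Phi_0\le k+1$ and
$$\Phi_{n-1}-\Phi_n=\tfrac12\,\mathbb E_I\big|E_I^{n-1}\,\triangle\,(E_{I\cup\{n\}}^{n-1}-b_n)\big|\ge0.\tag{3.1}$$
Put $\eta=\theta\delta/8$. Given $b_1,\dots,b_{n-1}$, call $b_n\in K_n$ *lazy* if $\Phi_n>(1-\eta)\Phi_{n-1}$.

*Claim 1: the lazy values have measure at most $\delta$.*

Suppose that a lazy value exists. Then $\Phi:=\Phi_{n-1}>0$ and $\mathbb E_I|E_I^{n-1}|\ge\Phi_n\ge\Phi/2$. The function
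$$\nu(d)=\mathbb E_I|E_I^{n-1}\triangle(E_I^{n-1}+d)|$$
is continuous, even and subadditive, and $\nu(0)=0$. Since $E_I^{n-1}\subset S$,
$$\int_0^1\nu=2\,\mathbb E_I\int_{E_I^{n-1}}\big|[y,y+1]\setminus E_I^{n-1}\big|\,dy\ge\theta\Phi .$$
So for each integer $0\le i\le2/\delta$ there is $d_i\in[0,1]$ with $\nu(d_i)=4i\eta\Phi$. By subadditivity, $\nu(d_i-d_{i'})\ge4\eta\Phi$ for $i\ne i'$.

On the other hand, (3.1) and the triangle inequality give $\nu(b-b')<4\eta\Phi$ for any lazy $b,b'$. Hence the translates of the lazy set by the $d_i$ are disjoint. There are more than $2/\delta$ of them, and they lie in an interval of length 2. This proves Claim 1.

*Claim 2: given $b_1,\dots,b_n$, the completions $(b_0,b_{n+1},\dots,b_k)$ to a point of $\mathcal X$ have measure at most $\Phi_n^{k-n+1}$.*

Fix $I\subset\{n+1,\dots,k\}$. Consider the forms $b_0+\sum_{i'\in I'}b_{i'}$ with $I'=I$ or $I'=I\triangle\{i\}$, $i>n$. They give a change of variables of determinant $\pm1$. So the measure is at most $|E_I^n|\prod_{i>n}|E^n_{I\triangle\{i\}}|$. Take the geometric mean over $I$ and apply the AM–GM inequality. This proves Claim 2.

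Put $m=\lceil\eta^{-1}\log((k+1)/\delta)\rceil$. After $m$ non-lazy choices we have $\Phi_n\le\delta$. Classify the points of $\mathcal X$ by the positions of their first $m$ non-lazy choices, or of all of them if there are fewer. There are at most $2^k$ classes.

A class with fewer than $m$ non-lazy choices has measure at most $\delta^{k-m}$, by Claim 1. If the $m$-th occurs at step $n$, the two claims bound the measure by $\delta^{n-m}\delta^{k-n+1}$. Thus $|\mathcal X|\le2^k\delta^{k-m}\ll_\delta(4\delta)^k$, because $m\ll_\delta\log(k+2)$. Replace $\delta$ by $\delta/4$. ∎

## 4. The main estimate

**Proposition 5.** Let $f$ be multiplicative with $|f|\le1$, and let $\exp(2\cdot10^6\ell^2)\le h\le X^{1/2}$. Put $T=X/h$ and $u=L/\log h$. Then
$$\int_{-T}^T|F|^2\ll_\varepsilon\mathfrak S+(\ell/L)^2u^\varepsilon.$$

*Proof.* By decreasing $h$ if necessary, we may assume that $u$ exceeds a large absolute constant. Put
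$$s=\lfloor\tfrac12\log h\rfloor,\quad R=\lceil10\log u\rceil,\quad J_1=\Big\lfloor\frac L{10R}\Big\rfloor,\quad\sigma=1+\log\frac{J_1}s,\quad\tau=10R\ell.$$
Then
$$J_0<s<J_1,\qquad\sigma\le\log u,\qquad R\le10\ell\le s/2,\qquad\tau\le\theta s/8.\tag{4.1}$$
Let $\mathcal I=\{s,\dots,J_1-1\}$, and call the primes in $(e^s,e^{J_1}]$ *medium*. Both $\sum_{j\in\mathcal I}1/j$ and $\sum_{p\text{ medium}}1/p$ are at most $\sigma$.

All tuples below have entries in $\mathcal I$, and the empty tuple is allowed. For $\mathbf j=(j_1,\dots,j_r)$ put
$$|\mathbf j|=\sum j_i,\qquad A_{\mathbf j}=\prod A_{j_i},\qquad\operatorname{wt}(\mathbf j)=\prod j_i^{-1}.$$
For integers $0\le y\le L/10$ put
$$B_y(t)=\sum_{Xe^{-y-R}/2\le m\le4Xe^{-y}}f(m)\beta_{J_1}(m)m^{-1-it}.$$
For $r\le R$ put $D_{\mathbf j}=A_{\mathbf j}B_{|\mathbf j|}$.

**Step 1: decomposition.** Apply (2.4) with $J=s$, and sort the integers with $\beta_s(n)=1$ by their medium prime factors. This gives $F=[G]_X$, where $G=G_0+G_1+G_2+G_3$ and:

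- $G_0$ has bounded coefficients supported on $\mathcal N\cap[X/2,4X]$.
- $G_1=\sum_{J_0\le j<s}A_j(t)\sum_{Xe^{-j}/6<m\le4Xe^{-j}}b_s(m)m^{-1-it}$.
- $G_2$ has coefficients $f(n)\beta_s(n)$, restricted to those $n\in[X/2,4X]$ with more than $R$ distinct medium prime factors.
- $G_3=\sum_{r=0}^R\frac1{r!}\sum_{\mathbf j\in\mathcal I^r}D_{\mathbf j}$.

Each $G_i$ has bounded coefficients supported in $[Xe^{-R}/2,4Xe^R]$.

Let $\mathcal U$ be the set of $|t|\le X$ such that $|A_j(t)|>e^{-\theta j}$ for some $J_0\le j\le L$. Lemma 2 gives $|\mathcal U|\ll X^{7\theta}$. Put $\Omega=[-2T,2T]\setminus\mathcal U$. In Steps 2–5 we prove that, for every $\varepsilon>0$,
$$\|G\|_{L^2(\Omega)}\ll_\varepsilon(\ell/L)u^\varepsilon.\tag{4.2}$$

**Step 2: the first three pieces.** By (2.1), $G_0$ has norm $O(L^{-5})$. The sums over $m$ in $G_1$ have length $\gg T$, so they have norm $O(1)$. Hence $\|G_1\|_{L^2(\Omega)}\ll\sum_{j\ge J_0}e^{-\theta j}\ll L^{-10}$.

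For $G_2$, apply Lemma 3 with $J=s$ and with $\alpha$ the indicator of the products of $R$ distinct medium primes. We have $\sum\alpha(a)/a\le\sigma^R/R!\le e^{-R}\le1/u$. Therefore
$$\|G_2\|_{2T}^2\ll h^{-1}+(J_0/(su))^2\ll(\ell/L)^2.$$

**Step 3: dominant tuples.** Let $\mathbf z$ have $r\le2R$ entries. The integers $m$ in $B_y$ have no medium prime factor. So the coefficients $c(n)$ of $A_{\mathbf z}B_y$ satisfy
$$|c(n)|\le r!,\qquad\sum|c(n)|/n\ll R,\qquad c(n)=0\ \text{ for }n<\tfrac12Xe^{|\mathbf z|-y-R}.\tag{4.3}$$
Write $x_+=\max(x,0)$. Since $Te^R/X\le e^{-s}$, (2.1) gives
$$\int_{-2T}^{2T}|A_{\mathbf z}B_y|^2\ll R\,(2R)!\,e^{(y-|\mathbf z|-s)_+}.$$
Define $\rho(t)\ge0$ by
$$\rho(t)^2=\sum_{\mathbf z,y}|A_{\mathbf z}(t)B_y(t)|^2e^{-(y-|\mathbf z|-s)_+},$$
where $\mathbf z$ has at most $2R$ entries and $0\le y\le L/10$. There are at most $L^{2R+1}$ terms, and $R(2R)!\le L^{R-1}$. Hence $\int_{-2T}^{2T}\rho^2\ll L^{3R}$.

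Call a tuple $\mathbf j$ with at most $R$ entries *dominant at $t$* if $|D_{\mathbf j}(t)|>e^{-\tau}\rho(t)$. There are at most $L^R$ tuples in $G_3$, and $e^{-\tau}=L^{-10R}$. So the non-dominant tuples contribute at most $L^{-9R}\rho(t)$ to $|G_3(t)|$. This function has norm $O(L^{-7})$.

**Step 4: dominant tuples are rare.** We claim that for $t\in\Omega$, $r\le R$ and $\delta\in(0,1)$,
$$\sum_{\mathbf j\in\mathcal I^r\text{ dominant at }t}\operatorname{wt}(\mathbf j)\ll_\delta(\delta\sigma)^r.\tag{4.4}$$

Fix $t\in\Omega$ and put $\operatorname{cost}(\mathbf z)=-\log|A_{\mathbf z}(t)|$. The cost lies in $[\theta|\mathbf z|,\infty]$ and is additive under concatenation. For real $y$ define
$$\psi(y)=\min_{\mathbf z}\Big(\operatorname{cost}(\mathbf z)+\tfrac12(y-|\mathbf z|)_+\Big),$$
the minimum being over tuples with at most $R$ entries. The function $\psi$ is finite, nondecreasing and $\frac12$-Lipschitz.

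Let $\mathbf j$ be dominant, let $\mathbf v$ be a subtuple, and let $\mathbf v'$ be its complement. For any $\mathbf z$ with at most $R$ entries, the pair $((\mathbf z,\mathbf v'),|\mathbf j|)$ occurs in the definition of $\rho$. Thus
$$|A_{\mathbf z}A_{\mathbf v'}B_{|\mathbf j|}|\,e^{-(|\mathbf v|-s-|\mathbf z|)_+/2}\le\rho<e^\tau|A_{\mathbf v}A_{\mathbf v'}B_{|\mathbf j|}|.$$
Cancel the common factor, which is nonzero, and optimize over $\mathbf z$. This gives $\psi(|\mathbf v|-s)\ge\operatorname{cost}(\mathbf v)-\tau$. Also $\psi(|\mathbf v|)\le\operatorname{cost}(\mathbf v)$ by definition. Hence
$$\operatorname{cost}(\mathbf v)-\tau\le\psi(y)\le\operatorname{cost}(\mathbf v)\qquad(|\mathbf v|-s\le y\le|\mathbf v|).\tag{4.5}$$

For $W\in\mathcal I$ define the closed sets
$$\Pi=\{y:\psi(y)-\psi(y-s/2)\le\tau\},\qquad S_W=\{y\in\Pi:\psi(y+W)-\psi(y)\ge\theta W-\tau\}.$$
Suppose that a dominant $\mathbf j$ has an entry equal to $W$, and that the subtuple $\mathbf v$ omits this entry. Apply (4.5) to $\mathbf v$ and to $(\mathbf v,W)$. Since $R\le s/2$, we obtain
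$$[\,|\mathbf v|-R,\ |\mathbf v|\,]\subset S_W.\tag{4.6}$$

Next we show that $S_W$ has gaps. Let $K$ be a closed interval of length $s/2$ that meets $\Pi$, and put $y^*=\max(K\cap\Pi)$. Then $K\cap\Pi\subset[y^*-s/2,y^*]$, so $\int_{K\cap\Pi}\psi'\le\tau$. For $y\in S_W$, cover $[y,y+W]$ by at most $3W/s$ intervals of length $s/2$. This gives
$$\theta W-\tau\le\int_y^{y+W}\psi'\le\frac{3\tau W}s+\tfrac12\big|[y,y+W]\setminus\Pi\big|.$$
Since $W\ge s$ and $\tau\le\theta s/8$, it follows that
$$\big|[y,y+W]\setminus S_W\big|\ge\theta W\qquad(y\in S_W).\tag{4.7}$$

We can now count. The bound (4.4) is trivial for $r\le1$, so let $r\ge2$. Fix the position and the value $W$ of a smallest entry of $\mathbf j$. For each other entry fix the integer $n_i$ with $n_iW\le j_i<(n_i+1)W$. Then $1\le n_i\le J_1/W$.

To each dominant tuple with these data attach the unit cube $\prod(j_i-1,j_i]$ in the other $r-1$ coordinates. These cubes are disjoint and lie in a box of side $W$. By (4.6), every point in them has all its subset sums in $S_W$.

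Rescale by $W$. By (4.7), Lemma 4 applies with $k=r-2$, and shows that there are $O_\delta(\delta^rW^{r-1})$ such tuples. Each has weight at most $W^{-r}\prod n_i^{-1}$. Summing over the $n_i$, over $W$ and over the position gives $O_\delta(r\delta^r\sigma^r)$. Replacing $\delta$ by $\delta/2$ proves (4.4).

**Step 5: the dominant part of $G_3$.** Let $\mathbf j\in\mathcal I^r$. Apply Lemma 3 with $J=J_1$, where $\alpha(a)$ counts the representations $a=p_1\cdots p_r$ with $p_i\in\mathcal P_{j_i}$. Using (4.3) for the diagonal, we get
$$\|D_{\mathbf j}\|_{2T}^2\ll\frac{R\,r!\,e^R}h+R\Big(\frac{J_0}{J_1}\Big)^24^r\operatorname{wt}(\mathbf j)^2\ll R^3\Big(\frac\ell L\Big)^24^r\operatorname{wt}(\mathbf j)^2.$$
The first term was absorbed because $h\ge e^\tau=L^{10R}$ and $\operatorname{wt}(\mathbf j)\ge L^{-R}$.

Apply Cauchy–Schwarz and (4.4) at each $t\in\Omega$, and then integrate:
$$\int_\Omega\Big|\sum_{\mathbf j\in\mathcal I^r\text{ dominant at }t}D_{\mathbf j}(t)\Big|^2dt\ll_\delta(\delta\sigma)^r\sum_{\mathbf j\in\mathcal I^r}\frac{\|D_{\mathbf j}\|_{2T}^2}{\operatorname{wt}(\mathbf j)}\ll R^3\Big(\frac\ell L\Big)^2(4\delta\sigma^2)^r.$$
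Take square roots, divide by $r!$ and sum over $r$. Together with Step 3 this gives
$$\|G_3\|_{L^2(\Omega)}\ll_\delta R^{3/2}(\ell/L)e^{2\sqrt\delta\,\sigma}\le R^{3/2}(\ell/L)u^{2\sqrt\delta}.$$
Since $R\ll\log u$, (4.2) follows.

**Step 6: return to $F$.** Let $\mathcal U'$ be the set of $|t|\le T$ with $\int|\kappa(\xi)|1_{\mathcal U}(t+\xi)\,d\xi>X^{-\theta}$. By Markov's inequality, $|\mathcal U'|\ll X^{8\theta}$. So $\mathcal U'$ is sparse and $\int_{\mathcal U'}|F|^2\le\mathfrak S$.

For the remaining $|t|\le T$, write $F(t)=\int\kappa(\xi)X^{i\xi}G(t+\xi)\,d\xi$ and split the integral into three parts.

- The part with $t+\xi\in\Omega$ has norm $\ll\|G\|_{L^2(\Omega)}$, by Minkowski's inequality.
- The part with $t+\xi\in\mathcal U$ has squared norm $\ll X^{-\theta}\int_{-X}^X|G|^2\ll X^{-\theta}e^R$, by Cauchy–Schwarz and (2.1).
- In the rest $|\xi|>T$. This part is $O(RT^{-10})$ pointwise, since $|G|\ll R$.

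The proposition now follows from (4.2). ∎

## 5. Sparse sets of frequencies

We need the following Halász–Montgomery inequalities. The versions for primes follow [Me, §2.1] and [MR, Lemma 11].

**Lemma 6.** Let $\mathcal U$ be sparse, and let $c$ be supported on $[N,100N]$, where $N\ll X$.

1. If $N\gg X^{2/5}$, then $\int_{\mathcal U}|D_c|^2\ll N^{-1}\sum|c(n)|^2$.
2. Suppose that $c$ is supported on primes. Suppose also that either $N\gg X^{2/5}$, or $N\ge\exp(L^{9/10})$ and $|\mathcal U|\le\exp(L^{1/6})$. Then $\int_{\mathcal U}|D_c|^2\ll(N\log N)^{-1}\sum|c(n)|^2$.

*Proof.* Fix a smooth $w_0\ge1_{[1,100]}$ with compact support in $(0,\infty)$. Let $\nu(n)\ge0$ be at least 1 on the support of $c$, and put $Z(t)=\sum\nu(n)w_0(n/N)n^{it}$. Duality and Schur's test give
$$\int_{\mathcal U}|D_c|^2\le\Big(\sup_{t\in\mathcal U}\int_{\mathcal U}|Z(t-t')|\,dt'\Big)\sum\frac{|c(n)|^2}{n^2}.$$
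Let $|t|\le X$. For $\nu=1$, Mellin inversion and Weyl's bound $\zeta(\frac12+it)\ll(1+|t|)^{0.17}$ give
$$Z(t)\ll N(1+t^2)^{-1}+N^{1/2}X^{0.17}.$$

Next let $\nu(n)=\sum_{d\mid n}\lambda_d^+$ be an upper bound sieve of level $X^{1/100}$, with $|\lambda_d^+|\le1$ and $\sum\lambda_d^+/d\ll1/L$ [IK, Lemma 6.3]. The same calculation for each $d$ gives
$$Z(t)\ll NL^{-1}(1+t^2)^{-1}+N^{1/2}X^{0.175}.$$

Finally let $\nu=\Lambda/\log N$ and $N\ge\exp(L^{9/10})$. The Vinogradov–Korobov zero-free region gives
$$Z(t)\ll N(\log N)^{-1}(1+t^2)^{-1}+N\exp(-L^{1/5}).$$
Integrating these three bounds proves the three assertions. ∎

**Proposition 7.** If $f=\lambda\chi$, then $\mathfrak S\ll_{A,B}L^{-A}$ for every $A$.

*Proof.* Let $A\ge2$. We use a standard consequence of the Vinogradov–Korobov region [Mo, Ch. 9] and Siegel's theorem (cf. [Me, §2.1]). For $g\in\{\lambda,\mu\}$,
$$\sum_{N<n\le N'}g(n)\chi(n)n^{-1-it}\ll_{A,B}L^{-A}\qquad(X^{1/10}\le N\le N'\le X^2,\ |t|\le2X).\tag{5.1}$$
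In particular $\int_{|t|\le L^A}|F|^2\ll L^{-A}$. So let $\mathcal U$ be a sparse subset of $\{L^A<|t|\le X/4\}$.

Write $g=g_1+g_2$, where $g_1$ is the restriction of $g$ to $n\le X^{1/10}$. Let $1_\square=\lambda*1$ be the indicator of the squares. Expanding $\lambda=\lambda*\mu*1$ gives Vaughan's identity in the form
$$\lambda=\mu_1*1_\square+\lambda_1-\lambda_1*\mu_1*1+\lambda_2*(\mu_2*1).$$

The first term contributes $O(X^{-0.45})$ to $F(t)$, and the second contributes nothing. For $d\le X^{1/5}$, Mellin inversion and the convexity bound for Dirichlet $L$-functions give
$$\sum_n\chi(n)w(dn/X)n^{-1-it}\ll(1+t^2)^{-1}+X^{-1/10}.$$
The third term contributes at most $O(L^2)$ times this. So the first three terms have squared norm $O(L^{-A})$ on $\mathcal U$.

The fourth term splits into $O(L)$ expressions $[D_1D_2]_X$. Here $D_1$ and $D_2$ have coefficients $\lambda_2\chi$ and $(\mu_2*1)\chi$ on dyadic ranges whose lengths have product $\asymp X$. By (5.1), both are $O(L^{1-A})$ for $|t|\le2X$; for $D_2$, sum over the $\mu_2$ variable first. By Lemma 6(1), the longer one has squared norm $O(L^3)$ on every translate of $\mathcal U$.

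By (2.2) and Minkowski's inequality, the fourth term therefore has norm $O(L^{7/2-A})$, the shifts $|\xi|>X$ being negligible. Since $A$ is arbitrary, the result follows. ∎

**Proposition 8.** For every multiplicative $f$ with $|f|\le1$, we have $M\le\ell+O(1)$ and $\mathfrak S\ll(1+M)^4e^{-2M}$.

*Proof.* Put $\mathbb D(t,y)=\sum_{p\le y}(1-\operatorname{Re}f(p)p^{-it})/p$. Let $3\le y\le X$ and $|t|\le X-1$. Following [Me, §4.2], average $\mathbb D(t+\xi,X)$ over $0\le\xi\le1/\log y$. The primes up to $y$ give $\mathbb D(t,y)+O(1)$. For $p>y$, the mean of $p^{-i\xi}$ is $O(\log y/\log p)$. Hence
$$M\le\mathbb D(t,y)+\log(L/\log y)+O(1).\tag{5.2}$$
Taking $y=3$ gives $M\le\ell+O(1)$. So $\mathfrak h:=(1+M)e^{-M}$ satisfies $\ell/L\ll\mathfrak h\le1$.

Halász's theorem in the form [GS, Corollary 1] states that
$$\frac1y\Big|\sum_{n\le y}f(n)n^{-it}\Big|\ll(1+M')e^{-M'}+\frac1L+\frac{\log\log y}{\log y},\qquad M'=\min_{|t'-t|\le2L}\mathbb D(t',y).$$
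The function $(1+x)e^{-x}$ decreases for $x\ge0$, so (5.2) gives
$$\frac1y\Big|\sum_{n\le y}f(n)n^{-it}\Big|\ll\min\Big(1,\frac{\mathfrak hL}{\log y}\Big)\qquad(|t|\le X/2).\tag{5.3}$$

Fix a sparse $\mathcal U\subset[-X/4,X/4]$ and put $N(Y)=\|F_Y\|_{L^2(\mathcal U)}$. Let $X^{9/10}\le Y\le X$. Lemma 6(1) gives $N(Y)\ll1$. For $n\in[Y/2,4Y]$ with squarefull part $n^\sharp$,
$$f(n)\log Y=\sum_{pm=n}f(p)f(m)\log p+O(1+\log n^\sharp).$$
The error has bounded mean square. So, by Lemma 6(1),
$$(\log Y)F_Y(t)=\sum_p\frac{f(p)\log p}{p^{1+it}}F_{Y/p}(t)+E(t),\qquad\|E\|_{L^2(\mathcal U)}\ll1.\tag{5.4}$$

Put $J_*=\lceil L^{9/10}\rceil$. For $J_*\le j\le\log4Y$, the primes in $\mathcal P_j$ contribute $[\tilde A_jC_j]_Y$ to (5.4), where
$$\tilde A_j(t)=\sum_{p\in\mathcal P_j}\frac{f(p)\log p}{p^{1+it}},\qquad C_j(t)=\sum_{Ye^{-j}/6<m\le4Ye^{-j}}\frac{f(m)}{m^{1+it}}.$$
Put $c_j=\sup_{|t|\le X/2}|C_j(t)|$. By (5.3) and partial summation, $c_j\ll\min(1,\mathfrak hL/\log(3+Ye^{-j}))$. Therefore $\sum_jc_j\ll(1+M)\mathfrak hL$.

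We claim that $\tilde A_jC_j$ has norm $O(c_j+1/L)$ on every sparse subset of $[-X/2,X/2]$. If $e^j\ge X^{2/5}$, this holds because $\tilde A_j$ has norm $O(1)$ by Lemma 6(2).

Otherwise $C_j$ has norm $O(1)$ by Lemma 6(1), which handles the part where $|\tilde A_j|\le1/L$. By Lemma 2 with $V=L^2$, the remaining part has measure at most $\exp(L^{1/6})$. On that part $\tilde A_j$ has norm $O(1)$, again by Lemma 6(2). This proves the claim.

Apply the claim to $\mathcal U+\xi$ in (2.2), the shifts $|\xi|>X/4$ being negligible. Treat the primes $p\le e^{J_*}$ in (5.4) by Minkowski's inequality. We obtain
$$N(Y)\ll(1+M)\mathfrak h+L^{-1/10}\sup_{Ye^{-J_*}\le Y'\le Y}N(Y').$$
Ten iterations give $N(X)\ll(1+M)\mathfrak h+1/L\ll(1+M)^2e^{-M}$. ∎

**Proof of Theorems 1 and 2.** Take $C=4\cdot10^6$. Combine Lemma 1, Proposition 5 with $\sqrt h$ in place of $h$, and Proposition 7 or 8. The term $1/h$ is negligible. The last assertion of Theorem 2 follows from $e^{-M}\gg1/L$. ∎

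## 6. Shorter intervals

Here we extract a single prime, which may be much larger than $h$. We use a local expansion estimate, proved by the trace method in the spirit of Helfgott and Radziwiłł [HR]. In place of counting walks, we use decoupling for matrices with independent columns, as in [Ve].

**Lemma 9.** Let $h\le X^{1/2}$ and $J_0\le j\le\min(h^{1/24},\frac1{10}\sqrt{L\log h})$. Put $P=e^j$. For $z\ge0$ and $0\le v\le Ph$, let $\mathcal E(z,v)$ be the matrix indexed by $\mathcal P_j$ with zero diagonal and with entries
$$\mathcal E_{pp'}(z,v)=\#\{n\in(z,z+v]:pp'\mid n\}-v/(pp')\qquad(p\ne p').$$
Then, for $Z\ge X$, its operator norm satisfies $Z^{-1}\int_0^Z\|\mathcal E(z,v)\|\,dz\ll j^{1/2}h^{3/4}$.

*Proof.* The entries are bounded by 1, so we may assume that $P>h^{3/4}$. Fix the fractional part $\{z\}$, and put $n_0=\lfloor z\rfloor$ and $N=\lfloor\{z\}+v\rfloor$. Define the vectors
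$$\mathbf u_p=(1_{p\mid n_0+n}-1/p)_{1\le n\le N}.$$
Then $|\mathbf u_p|^2\ll h$, and $\langle\mathbf u_p,\mathbf u_{p'}\rangle=\mathcal E_{pp'}+O(1/P)$ for $p\neq p'$. Let $\Gamma$ be their Gram matrix with its diagonal set to zero. Then $\|\Gamma-\mathcal E\|\ll1$.

First let $n_0$ be uniform modulo $\prod_{p\in\mathcal P_j}p$, so that the $\mathbf u_p$ are independent. The large sieve gives
$$\sum_p\mathbb E|\langle\mathbf u_p,\mathbf a\rangle|^2=\sum_p\frac1{p^2}\sum_{b=1}^{p-1}\Big|\sum_na_ne^{2\pi ibn/p}\Big|^2\ll\Big(1+\frac N{P^2}\Big)|\mathbf a|^2\ll h^{1/4}|\mathbf a|^2.\tag{6.1}$$
Write $\|Y\|_{(j)}=(\mathbb E\|Y\|^{2j})^{1/(2j)}$. The matrix Rosenthal inequality [CGT, Theorem A.1] states that a matrix $Y$ with independent columns $\mathbf y_i$ of dimension $e^{O(j)}$ satisfies
$$\|Y\|_{(j)}\ll\Big\|\sum_i\mathbb E\,\mathbf y_i\mathbf y_i^{\mathsf T}\Big\|^{1/2}+j^{1/2}\Big(\mathbb E\max_i|\mathbf y_i|^{2j}\Big)^{1/(2j)}.\tag{6.2}$$

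Split $\mathcal P_j$ into two sets, and let $U_1,U_2$ be the matrices with the corresponding columns $\mathbf u_p$. By (6.1) and (6.2), $\|U_1\|_{(j)}\ll(jh)^{1/2}$.

Let $p'$ lie in the second set, and condition on $n_0\bmod p'$. Then $|U_1^{\mathsf T}\mathbf u_{p'}|^2$ is a sum of $O(P)$ independent bounded terms. Each has mean $O(h/P)$, since the expected number of multiples of $pp'$ in the interval is $O(h/P)$. Hence $\mathbb E\exp(|U_1^{\mathsf T}\mathbf u_{p'}|^2)\le e^{O(h)}$. As $j\le h$, summing over $p'$ gives
$$\Big(\mathbb E\max_{p'}|U_1^{\mathsf T}\mathbf u_{p'}|^{2j}\Big)^{1/(2j)}\ll h^{1/2}.$$
Now apply (6.2) to $U_1^{\mathsf T}U_2$ conditionally on $U_1$, and use (6.1):
$$\|U_1^{\mathsf T}U_2\|_{(j)}\ll h^{1/8}\|U_1\|_{(j)}+(jh)^{1/2}\ll j^{1/2}h^{5/8}.$$
The matrix $\Gamma$ is four times the average, over all splittings, of $U_1^{\mathsf T}U_2$ padded with zeros. So $\|\Gamma\|_{(j)}\ll j^{1/2}h^{5/8}$.

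To pass to $0\le n_0\le Z$, put $k=\lceil4j/\log h\rceil$. Then $k\le6j/\log h\le j$ and $kj\le0.06L$. The trace of $\Gamma^{2k}$ is a sum of at most $(eP)^{2k}$ products. Each has size $e^{O(k)}$ and period at most $(eP)^{2k}$ in $n_0$. So the mean of the trace over $0\le n_0\le Z$ differs from its mean in the independent model by $O(e^{5jk}/X)=O(1)$.

We have $\|\Gamma\|^{2k}\le\operatorname{tr}\Gamma^{2k}\le eP\|\Gamma\|^{2k}$ and $P^{1/(2k)}\le h^{1/8}$. Hölder's inequality now gives the lemma. ∎

**Proof of Theorem 3.** Let $f=\lambda\chi$. By Lemma 1, it suffices to prove that, for $3\le h\le X^{1/2}$ and $T=X/h$,
$$\|F\|_T^2\ll\ell^2\Big(h^{-1/12}+\frac1{L\log h}\Big).\tag{6.3}$$
Put $J=\lfloor\min(h^{1/24},\frac1{10}\sqrt{L\log h})\rfloor$. If $J\le J_0$, then (6.3) follows from (2.1). So assume that $J>J_0$, and define
$$\gamma(y)=\frac Xy\,w(y/X)\int\overline{F(t)}\,\hat\phi(t/T)y^{-it}dt.$$
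By (2.3), the integral is a sum over $O(h)$ integers near $y$, and this gives $\gamma\ll1$ and $\gamma'\ll1/h$. Also $\|F\|_T^2=X^{-1}\sum f(n)\gamma(n)$.

Insert (2.4). The term $f\beta_J$ gives $\int[D_{f\beta_J}]_X\overline F\,\hat\phi(t/T)\,dt$, which we bound by Cauchy–Schwarz and Lemma 3. With $\Theta_j(y)=\sum_{p\in\mathcal P_j}f(p)\gamma(py)$, we get
$$\|F\|_T^2\ll\sum_{J_0\le j<J}\frac1X\sum_m|\Theta_j(m)|+\Big(h^{-1/2}+\frac{J_0}J\Big)\|F\|_T+L^{-10}.\tag{6.4}$$

Fix $j$ and put $P=e^j$. The function $\Theta_j$ is supported on $y\asymp X/P$, and
$$\Theta_j(y)=\frac Xy\int\kappa(\xi)(X/y)^{i\xi}\int A_j(t+\xi)\overline{F(t)}\,\hat\phi(t/T)y^{-it}\,dt\,d\xi.$$
Minkowski's inequality and Plancherel's theorem give
$$\int|\Theta_j|^2\ll XP\sup_\xi\int|A_j(t+\xi)F(t)\hat\phi(t/T)|^2dt\ll XP(h^{-1}+L^{-20}).\tag{6.5}$$
For the last step, the range $|t|>X/4$ gives $O(1/h)$ by (2.1). Within $|t|\le X/4$, the set where $|A_j(t+\xi)|>e^{-\theta j}$ is sparse by Lemma 2, so Proposition 7 applies to it. Elsewhere $|A_j(t+\xi)|\le L^{-10}$.

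Next we compare $\sum_m|\Theta_j(m)|^2$ with $\int|\Theta_j|^2$ by expanding both squares. The terms with $p=p'$ are $O(X)$ in total. The other terms contribute $\sum_{p\ne p'}\int\Psi_{pp'}\,d\nu_{pp'}$ to the difference. Here $\nu_{pp'}$ is counting measure on the multiples of $pp'$ minus $dz/(pp')$, and
$$\Psi_{pp'}(z)=f(p)\overline{\gamma(z/p)}\cdot\overline{f(p')}\gamma(z/p').$$
This function is supported in $[XP/2,11XP]$. Put $H=Ph$. Averaging over intervals of length $H$ and integrating by parts, we find
$$\int\Psi_{pp'}\,d\nu_{pp'}=\frac1H\int_0^{11XP}\Big(\Psi_{pp'}(z+H)\mathcal E_{pp'}(z,H)-\int_0^H\Psi'_{pp'}(z+v)\mathcal E_{pp'}(z,v)\,dv\Big)dz.$$
For each $z$, both $\Psi_{pp'}$ and $H\Psi_{pp'}'$ are sums of at most two products of a bounded function of $p$ and a bounded function of $p'$. By Lemma 9, the sum over $p\ne p'$ is therefore
$$\ll H^{-1}\cdot XP\cdot|\mathcal P_j|\cdot j^{1/2}h^{3/4}\ll XPh^{-1/4}.$$

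With (6.5), this gives $\sum_m|\Theta_j(m)|^2\ll XP(h^{-1/4}+L^{-20})$. By Cauchy–Schwarz, each $j$ contributes $O(h^{-1/8}+L^{-10})$ to (6.4). Hence
$$\|F\|_T^2\ll Jh^{-1/8}+L^{-9}+(J_0/J)^2,$$
which implies (6.3). ∎
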